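\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{\textsc{The Free Products which Embed in\\ R. Thompson's Group $V$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the free products which embed in R. Thompson's group $V$. A free product of two non-trivial groups embeds if and only if both factors are countable and act on trees with finite vertex stabilizers. For finitely generated factors, this means that both are virtually free. The same criterion decides which acylindrically hyperbolic groups embed. In particular, hyperbolic subgroups of $V$ are virtually free, and $V$ contains no closed surface group of genus at least two. We deduce the non-embedding results from an alternative: a finitely generated subgroup of $V$ either contains a wreath product $C\wr\Z$ with $C\neq1$, or virtually maps with finite kernel to a direct product of free groups.
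\end{abstract}

\section{Introduction}

We determine exactly which free products occur as subgroups of R. Thompson's group $V$. Bleak and Salazar-D\'iaz \cite{BS} showed that $V$ contains many free products, with factors built from finite groups, $\Z$ and $\Q/\Z$, but that it does not contain $\Z^2*\Z$. We extend both of their results until they meet. As in their work, the main tool is the topological dynamics of $V$ on the Cantor set $\CC$.

Let $\PP$ denote the class of groups which
\begin{enumerate}
\item are countable, and
\item act on some tree with finite vertex stabilizers.
\end{enumerate}
These are the fundamental groups of countable graphs of finite groups \cite{Serre}. The class is closed under subgroups and free products, and it contains every countable locally finite group. Its finitely generated members are the finitely generated virtually free groups. Its torsion-free members are the countable free groups.

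Following \cite{BS,BB}, we call $G\le V$ \emph{demonstrative} if some non-empty open subset of $\CC$ is moved off itself by every non-trivial element of $G$. Our first two theorems give the classification.

\begin{theorem}\label{embedding}
Every group in $\PP$ embeds in $V$ as a demonstrative subgroup.
\end{theorem}

\begin{theorem}\label{classification}
If $H_1$ and $H_2$ are non-trivial groups, then $H_1*H_2$ embeds in $V$ if and only if $H_1,H_2\in\PP$. More generally, an acylindrically hyperbolic group embeds in $V$ if and only if it lies in $\PP$.
\end{theorem}

Thus $H*\Z$ fails to embed for \emph{every} finitely generated group $H$ which is not virtually free. Embeddability cannot be tested on finitely generated subgroups. For example, $(\Z\times\bigoplus_{\mathbb N}\Z/2)*\Z$ does not embed, although each of its finitely generated subgroups does.

The source of the obstruction is a statement about all finitely generated subgroups of $V$. For $G\le V$ and $F\subset\CC$, let $G^0_F$ be the group of elements of $G$ which are the identity on some neighborhood of $F$.

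\begin{theorem}\label{alternative}
For a finitely generated group $G\le V$, the following are equivalent.
\begin{enumerate}
\item $G$ has no subgroup $C\wr\Z$ with $C$ a non-trivial cyclic group.
\item $G^0_F=1$ for some finite set $F\subset\CC$.
\item Some finite index subgroup of $G$ maps with finite kernel to a direct product of finitely many free groups.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{consequences}
Let $G\le V$.
\begin{enumerate}
\item If $G$ is finitely generated, then $G$ is virtually free, or contains $\Z^2$, or contains $(\Z/p)\wr\Z$ for some prime $p$. In particular, if $G$ is hyperbolic then it is virtually free.
\item If $G$ is torsion-free, then $G$ is free or contains $\Z^2$.
\item If $G=H_1*H_2$ with $|H_1|\ge3$ and $|H_2|\geq2$, then there are disjoint non-empty sets $P_1,P_2\subset\CC$ with $P_2h\subset P_1$ for all $1\ne h\in H_1$ and $P_1h\subset P_2$ for all $1\neq h\in H_2$.
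\end{enumerate}
\end{corollary}

The last part says that these free products all come from Ping-Pong. It answers Question 1 in the arXiv version of \cite{BS}.

Much of the interest in subgroups of $V$ comes from formal languages. Holt, Rees, R\"over and Thomas \cite{HRRT} conjectured that the groups with context-free co-word problem are not closed under free products. Lehnert's conjecture, in the form given in \cite{BMN}, asserts that these groups are exactly the finitely generated subgroups of $V$.

The results closest to ours are the following; older obstructions are surveyed in \cite{BCR}. Corwin and Haymaker \cite{CH} showed that $\Z^2*\Z$ is the only obstruction to embedding a right-angled Artin group in $V$. Bennett and Bleak \cite{BB} proved that the finitely generated groups with demonstrative embeddings are the virtually free ones, and that countable virtually free groups have such embeddings. Theorem \ref{embedding} and Proposition \ref{cd} show that, without finite generation, the class in question is exactly $\PP$.

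More recently, Hyde, Skipper and Zaremsky \cite{HSZ} proved that the orbital Schreier graphs of finitely generated subgroups of $V$ are quasi-trees. Jaspars \cite{Jaspars} and Bodart, D'Angeli, Perego and Rodaro \cite{BDPR} characterized these subgroups by context-free actions. It is also shown in \cite{BDPR} that such a subgroup is virtually abelian or contains a non-abelian free semigroup, which Theorem \ref{alternative} recovers. For piecewise linear actions on the circle, restrictions on hyperbolic and acylindrically hyperbolic groups were obtained in \cite{DEKK}.

The quasi-tree theorem forces a finitely generated subgroup which is not virtually free to have infinite point stabilizers. Our main difficulty is to pass from one point to many points at once. This is done in Proposition \ref{small}.

We leave two questions open. The first is the original motivation of \cite{BS}, and our methods do not settle it.

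\begin{question}
Does $\Z^2*\Z$ have context-free co-word problem?
\end{question}

\begin{question}
Can the finite kernel in Theorem \ref{alternative}(3) be taken to be trivial?
\end{question}

\section{Basic tools}

\subsection{The Cantor set and the group $V$}

Let $\CC=\{0,1\}^{\mathbb N}$. For a finite word $u$, the \emph{cone} $\CC_u$ consists of the sequences beginning with $u$, and its \emph{depth} is $|u|$. A \emph{prefix replacement} is a map $\CC_u\to\CC_v$ of the form $u\omega\mapsto v\omega$. A \emph{$V$-map} is a homeomorphism between clopen subsets of $\CC$ which is a prefix replacement on each cone of some finite partition of its domain. The group $V$ consists of the $V$-maps $\CC\to\CC$. Maps act on the right, $g^f=f^{-1}gf$, and $[g,f]=g^{-1}g^f$. We write $G_x$ for the stabilizer of a point $x$, and $G^0_x$ for $G^0_{\{x\}}$.

If $g$ is given near $x$ by $u\omega\mapsto v\omega$, put $\lambda(g,x)=|v|-|u|$. This is well defined and locally constant in $x$, and
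\[
\lambda(gh,x)=\lambda(g,x)+\lambda(h,xg).
\]
An element $g$ fixing $x$ lies in $V_x^0$ exactly when $\lambda(g,x)=0$. If $g$ fixes $x$ and $\lambda(g,x)\ne0$, then $x$ is an isolated fixed point of $g$, and $x$ is \emph{rational} (eventually periodic). The rational points form a countable $V$-invariant set.

A \emph{minimal set} for a group action is a non-empty closed invariant set in which every orbit is dense. Every non-empty compact invariant set contains one. An infinite minimal set in $\CC$ has no isolated points.

\subsection{Important points}

For $g\in V$, let $U(g)$ be the set of points near which some positive power of $g$ is the identity. Equivalently, $U(g)$ is the union of the finite orbits of $g$ over which $\lambda(g,\cdot)$ sums to zero. Call $g$ \emph{pure} if all its periodic points are fixed.

We use the following consequences of Brin's revealing pairs; see \cite[Section 10]{Brin} and \cite[Section 2]{BS}. Every element of $V$ has a pure positive power. If $g$ is pure, then
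\[
\Fix(g)=U(g)\sqcup A(g)\sqcup R(g),
\]
where $U(g)$ is clopen, and $A(g)$ and $R(g)$ are finite sets on which $\lambda(g,\cdot)$ is respectively positive and negative. Outside $U(g)\cup R(g)$, the maps $g^n$ converge locally uniformly to a locally constant map with values in $A(g)$, and $\lambda(g^n,\cdot)\to+\infty$ locally uniformly. The same holds for $g^{-1}$, with $A(g)$ and $R(g)$ exchanged. The points of $I(g)=A(g)\cup R(g)$ are the \emph{important points} of $g$.

Conjugating an element supported away from the important points is the starting point of the last step in \cite{BS}. We need it in the following form.

\begin{lemma}\label{displace}
Let $s$ be pure, and let $P$ be a compact set disjoint from $\Fix(s)$. For large $m$, the sets $Ps^{mj}$, $j\in\Z$, are pairwise disjoint. Consequently, if $s\in G\le V$ and $1\neq h\in G^0_{\Fix(s)}$, then $\langle h,s^m\rangle\cong\langle h\rangle\wr\Z$ for large $m$, and $G^0_F$ is infinite for every finite set $F$.
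\end{lemma}

\begin{proof}
For all large $n$, the set $Ps^n$ lies in a neighborhood of $A(s)$ which misses $P$. This gives the first claim. Now let $P$ be the closure of the support of $h$. The conjugates $h^{s^{mj}}$ are supported in the disjoint compact sets $Ps^{mj}$, which gives the wreath product. Only finitely many of these sets meet $F$.
\end{proof}

\subsection{Quoted results}

\begin{description}
\item[(N)] If a group is a finite union of cosets of subgroups, then one of these subgroups has finite index \cite{Neumann}. Hence, if $F$ and $F'$ are finite subsets of a $G$-set and every point of $F$ has infinite orbit, then $Fg\cap F'=\emptyset$ for some $g\in G$.
\item[(KL)] A finitely generated group whose Cayley graph has finite tree-width is virtually free \cite{KL}.
\item[(D)] A group $G$ acts on a tree with finite vertex stabilizers if and only if the augmentation ideal of $\Q G$ is a projective $\Q G$-module \cite{Dunwoody}.
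\item[(TW)] A \emph{bond} in a graph is a vertex set $P$, contained in a component $Y$, such that $P$ and $Y\setminus P$ are non-empty and connected. In a locally finite graph, a given edge is a boundary edge of only finitely many bonds having at most $b$ boundary edges \cite[Proposition 4.1]{TW}.
\item[(O)] A group is \emph{acylindrically hyperbolic} if it has an acylindrical action on a hyperbolic space which is non-elementary, that is, has two independent loxodromic elements. Fix such an action of $G$. If $N\le G$ is \emph{s-normal}, meaning that $N\cap N^g$ is infinite for all $g\in G$, then $N$ acts non-elementarily \cite[Section 7]{Osin}. If $g$ is loxodromic, then the elements commuting with some non-trivial power of $g$ all lie in one virtually cyclic subgroup $E(g)$ \cite[Lemma 6.5, Corollary 6.6]{DGO}. In particular, $g$ lies in no copy of $\Z^2$.
\end{description}

A free product of two non-trivial groups, not both of order two, acts acylindrically and non-elementarily on its Bass--Serre tree.

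\subsection{A tree of germs}

Form a graph on $\CC\times\Z$ by joining $(a\omega,n)$ to $(\omega,n-1)$ for $a\in\{0,1\}$. Each vertex has one lower and two higher neighbors, so each component is a $3$-regular tree. The group $V$ permutes the vertices by
\[
(x,n)g=(xg,\ n+\lambda(g,x)).
\]
Each element moves vertices a bounded distance, since $u\omega\mapsto v\omega$ moves them at most $|u|+|v|$. The stabilizer of $(x,0)$ is $V_x^0$.

The next lemma is a variant of results in \cite{BB,HSZ}.

\begin{lemma}\label{vfree}
Let $G\le V$ be finitely generated. If a normal subgroup $K$ of $G$ is a finite index subgroup of $G_x^0$ for some $x$, then $G/K$ is virtually free.
\end{lemma}

\begin{proof}
The rule $\theta(gK)=(x,0)g$ defines a map from $G/K$ to a $3$-regular tree, with fibers of size at most $[G_x^0:K]$. There is an $\ell$ such that adjacent vertices of the Cayley graph of $G/K$ have images at distance at most $\ell$. The $\theta$-preimages of the balls of radius $\ell$ are therefore the bags of a tree decomposition of finite width. Apply (KL).
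\end{proof}

\section{The free products which occur in $V$}

In this section we prove Theorem \ref{embedding}. We add one edge of a graph of groups at a time, always keeping part of the Cantor set in reserve for later steps.

\subsection{Extending a demonstrative group}

Call a non-empty clopen set $U$ a \emph{demonstration set} for $G\le V$ if the sets $Ug$, $g\in G$, are pairwise disjoint.

Any two non-empty clopen sets can be cut into the same number of cones, so there is a $V$-map between them. If a finite group $C\le V$ acts freely on $\CC$, then every $C$-invariant clopen set has a clopen fundamental domain. Combining these remarks gives the following. If $\phi\colon C\to C'$ is an isomorphism of finite subgroups acting freely, then there is a $\phi$-equivariant $V$-map from any non-empty $C$-invariant clopen set onto any non-empty $C'$-invariant clopen set.

\begin{lemma}\label{extend}
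Let $U$ be a demonstration set for $G\le V$, and let $U'\subsetneq U$ be non-empty and clopen. Let $C\le G$ be a finite subgroup acting freely on $\CC$. Let $G'$ be either
\begin{enumerate}
\item an amalgam $G*_CF$ with $F$ finite, or
\item the HNN extension of $G$ along an isomorphism $\phi\colon C\to C'$, where $C'\le G$ also acts freely.
\end{enumerate}
Then the inclusion of $G$ extends to an embedding of $G'$ in $V$ with demonstration set $U'$. In the first case, we can arrange that $F$ acts freely.
\end{lemma}

\begin{proof}
Put $O=U\setminus U'$, so that $U'G$ and $OG$ are disjoint. It suffices to extend the inclusion to a homomorphism for which $U'w\subset OG$ whenever $w\in G'\setminus G$.

(1) We may assume $F\ne C$. Let $D_1$ be a clopen fundamental domain for $C$ in $Y=\CC\setminus OC$. Write $F=f_1C\sqcup\dots\sqcup f_kC$ with $f_1=1$. Split $O$ into non-empty clopen sets $D_2,\dots,D_k$, and choose $V$-maps $\psi_i\colon D_1\to D_i$, with $\psi_1$ the identity. The map
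\[
D_1\times F\to\CC,\qquad (d,f_ic)\mapsto d\psi_ic
\]
is a bijection. It carries right multiplication to a free action of $F$ by elements of $V$, and this extends the action of $C$.

We have $Yf\subset OC$ for $f\in F\setminus C$, and $OCg\subset Y$ for $g\in G\setminus C$. Write $w=g_0h_1g_1\cdots h_rg_r$ with $r\ge1$, $h_i\in F\setminus C$, $g_i\in G$, and $g_i\notin C$ for $0<i<r$. Since $U'g_0\subset Y$, we obtain $U'w\subset OCg_r$.

(2) Split $O$ into non-empty clopen sets $O_-$ and $O_+$. Let $t\in V$ be the union of $\phi$-equivariant $V$-maps
\[
\CC\setminus O_-C\to O_+C'\qquad\text{and}\qquad O_-C\to\CC\setminus O_+C'.
\]
Then $c^t=\phi(c)$ for $c\in C$. Write $w=g_0t^{\pm1}g_1\cdots t^{\pm1}g_r$, with $r\geq 1$ and with no subword $t^{-1}ct$ ($c\in C$) or $tc't^{-1}$ ($c'\in C'$). Apply the letters of $w$ to $U'$ in turn. By induction, the image lies in $O_+C'$ after each letter $t$, and in $O_-C$ after each letter $t^{-1}$. Hence $U'w\subset OG$.
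\end{proof}

\subsection{Graphs of finite groups}

\begin{proof}[Proof of Theorem \ref{embedding}]
Write $G\in\PP$ as the fundamental group of a countable connected graph of finite groups. Exhaust the graph by finite connected subgraphs, adding one edge at a time. This writes $G$ as a union $1=G_0\le G_1\le\cdots$, where $G_1$ is a vertex group. Each later step is an amalgam with a new vertex group or an HNN extension, taken along subgroups of vertex groups already present.

Put $U_n=\CC_0\cup\CC_{1^{n+1}}$. By Lemma \ref{extend} and induction, there are compatible embeddings of the $G_n$ in $V$ such that the vertex groups act freely and $U_n$ is a demonstration set for $G_n$. Their union embeds $G$, with demonstration set $\CC_0$.
\end{proof}

\section{Non-embedding results}

We first find, in any finitely generated subgroup of $V$, an element with only finitely many periodic points outside a set where the group acts as a finite group. We use it to study minimal sets and to prove Theorem \ref{alternative}. We then remove the hypothesis of finite generation.

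\subsection{An element with few periodic points}

Intersections of the sets $U(g)$, and products of high powers, were used by Hurtado and Militon \cite{HM} to find free subgroups of $V$; see also \cite{GV}. The next lemma needs no assumption on the position of the important points.

\begin{lemma}\label{combine}
For $g,h\in V$ there is $t\in\langle g,h\rangle$ with $U(t)=U(g)\cap U(h)$.
\end{lemma}

\begin{proof}
We may assume that $g$ and $h$ are pure. Write $U,A,R$ for $U(g),A(g),R(g)$, and put $W=\CC\setminus U$. If $a\in A$ is not fixed by $h$, then the points $ah^j$ are distinct, and near $a$ the maps $h^j$ converge uniformly to a point of $U$ or of $W$. So, after replacing $h$ by a large power, each $a\in A$ has a clopen neighborhood $N_a\subset W$ such that
\[
ah\in W\setminus R\qquad\text{or}\qquad N_ah^j\subset U\ \text{ for all }j\ge1.
\]
In the same way, each $r\in R$ has a clopen neighborhood $N_r\subset W$ such that
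\[
rh^{-1}\in W\setminus A\qquad\text{or}\qquad N_rh^{-j}\subset U\ \text{ for all }j\ge1.
\]
Put $N_A=\bigcup_a N_a$ and $N_R=\bigcup_r N_r$. Shrink the neighborhoods so that the first alternatives give $N_ah\subset W\setminus N_R$ and $N_rh^{-1}\subset W\setminus N_A$, respectively.

Let $c=\max|\lambda(h,\cdot)|$. Choose $m$ so large that $g^m$ maps $W\setminus N_R$ into $N_A$ with $\lambda>c$, and $g^{-m}$ maps $W\setminus N_A$ into $N_R$ with $\lambda>c$. Set $t=g^mh$, and let $O$ be a finite orbit of $t$.

Suppose $y\in O\cap(W\setminus N_R)$, so that $yg^m\in N_a$ for some $a$. The second alternative for $a$ would give $yt^j\in U$ for all $j\ge1$, which is impossible as $y$ is periodic. Hence $yt\in W\setminus N_R$, and also $\lambda(t,y)>0$. Repeating this, we find that $\lambda(t,\cdot)>0$ on all of $O$.

Suppose instead that $y\in O\cap N_r$. The second alternative for $r$ would give $yt^{-j}\in U$ for all $j\geq1$. Hence $yh^{-1}\in W\setminus N_A$, so $yt^{-1}\in N_R$ and $\lambda(t^{-1},y)>0$. Thus $\lambda(t^{-1},\cdot)>0$ on all of $O$.

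In both cases $O$ misses $U(t)$. So every orbit in $U(t)$ lies in the open set $U$, where $t=h$. This proves $U(t)\subset U(g)\cap U(h)$, and the reverse inclusion is clear.
\end{proof}

The pumping argument in the next proof is of the kind behind R\"over's theorem that finitely generated torsion subgroups of $V$ are finite \cite{Rover}; compare \cite{HM}.

\begin{lemma}\label{elliptic}
Let $G\le V$ be finitely generated, and put $Z=\bigcap_{g\in G}U(g)$. Then $Z$ is clopen and invariant, $G$ acts on $Z$ through a finite quotient, and $Z=U(s)$ for some pure $s\in G$.
\end{lemma}

\begin{proof}
Invariance follows from $U(g^f)=U(g)f$. Fix a finite symmetric generating set. Choose $\ell\geq1$ so that each generator is a prefix replacement on every cone of depth $\ell$, with $|\lambda|\le\ell$. For a product $g=f_1\cdots f_n$ of generators and a point $x$, write $x_i=xf_1\cdots f_i$ and $\lambda_i=\lambda(f_1\cdots f_i,x)$. Induction on $n$ shows:
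\begin{quote}
$(*)$ If $d\geq 0$ and $\lambda_i\ge-d$ for all $i$, then $g$ is a prefix replacement on the cone of depth $\ell+d$ containing $x$.
\end{quote}

Put $d=\ell2^\ell$, and suppose that $x\in Z$ and $\lambda_n>d$. Call $i\in\{0,\dots,n\}$ a \emph{record} if $\lambda_j>\lambda_i$ for all $j>i$. The first record has $\lambda_i\le0$, the last is $n$, and the values at consecutive records differ by at most $\ell$. So there are more than $2^\ell$ records. Choose records $i<j$ with $x_i$ and $x_j$ in the same cone of depth $\ell$. By $(*)$, the element $h=f_{i+1}\cdots f_j$ maps this cone by a prefix replacement onto a deeper cone containing $x_j$, hence onto a proper subcone. Then $\lambda(h^m,x_i)>0$ for all $m\geq 1$, so $x_i\notin U(h)$. This contradicts $x_i\in Z$.

Taking inverses, we get $|\lambda|\le d$ on $G\times Z$. By $(*)$, each $g\in G$ maps every cone of depth $\ell+d$ meeting $Z$ by a prefix replacement onto a cone of depth at most $\ell+2d$. So these cones have finite orbits, and a finite index subgroup fixes all of them pointwise. Their union is therefore $Z$.

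Finally, the complement of $Z$ is compact, so $Z$ is the intersection of finitely many of the sets $U(g)$. Apply Lemma \ref{combine} repeatedly and pass to a pure power.
\end{proof}

\subsection{Small supports in a minimal set}

The next proposition is the heart of the paper. Its first step imitates the use of maps of least rank in the theory of Ellis semigroups and of synchronizing automata.

\begin{proposition}\label{small}
Let $\Gamma\le V$, and let $M\subset\CC$ be an infinite set which is minimal for every finite index subgroup of $\Gamma$. Let $s\in\Gamma$ be pure, with $U(s)\cap M=\emptyset$. Let $L$ be a normal subgroup of $\Gamma$, and suppose that its image $\bar L$ in $\operatorname{Homeo}(M)$ has an infinite stabilizer at every point of $M$. Then every neighborhood in $M$ of the finite set $R(s)\cap M$ contains the support of a non-trivial element of $\bar L$.
\end{proposition}

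\begin{proof}
We work in $M$ throughout. Put $A=A(s)\cap M$ and $R=R(s)\cap M$. Let $\pi_+\colon M\setminus R\to A$ and $\pi_-\colon M\setminus A\to R$ be the limits of $s^n$ and $s^{-n}$. Both are locally constant and onto, and $A$ and $R$ are non-empty.

\medskip\noindent\emph{Step 1: a contraction of least rank.}
By (N), there are elements $f\in\Gamma$ with $Af\cap R=\emptyset$. Choose one for which the set $T=Af\pi_+\subset A$ has least cardinality, and put $w_n=s^nfs^n$. We have locally uniform limits
\[
w_n\to\rho=\pi_+f\pi_+\ \text{ on }M\setminus R,\qquad
w_n^{-1}\to\rho'=\pi_-f^{-1}\pi_-\ \text{ on }M\setminus A.
\]
The map $\rho$ is locally constant and has image $T$.

Suppose $g\in\Gamma$ and $Tg\cap R=\emptyset$. For large $n$, the element $f'=fs^ngs^nf$ satisfies $Af'\cap R=\emptyset$ and $Af'\pi_+=Tg\rho$. By the choice of $f$, it follows that $\rho$ is injective on $Tg$.

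Let $\Theta\subset M^T$ be the closure of the $\Gamma$-orbit of the tuple $(a)_{a\in T}$. Since $\rho$ is locally constant, we conclude:
\begin{quote}
$(\dagger)$ If $z\in\Theta$ has no coordinate in $R$, then $a\mapsto z_a\rho$ is a bijection $T\to T$.
\end{quote}

\medskip\noindent\emph{Step 2: an element fixing part of $T$.}
We find $h\in L$, non-trivial on $M$, and a non-empty set $J\subset T$ such that
\[
h\text{ is the identity near }J\qquad\text{and}\qquad (T\setminus J)h\cap A=\emptyset .
\]
Let $Y\subset M^A$ be a minimal set in the orbit closure of the tuple $(a)_{a\in A}$. For $a\in A$ and $x\in M$, the closed set $\{y\in Y: y_a=x\}$ has empty interior in $Y$. Otherwise finitely many of its translates would cover $Y$, and projecting would give a finite invariant subset of $M$. By Baire's theorem, some $y\in Y$ has only irrational coordinates.

Fix $a_0\in T$, and let $L'$ be the stabilizer of $y_{a_0}$ in $\bar L$. Let $J$ be the set of $a\in T$ for which $y_a$ has a finite $L'$-orbit, so that $a_0\in J$. The subgroup of $L'$ fixing every $y_a$ with $a\in J$ has finite index. It is therefore infinite, and its orbits through the points $y_a$ with $a\in T\setminus J$ are infinite. By (N), it contains an element $h\ne1$ such that
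\[
y_ah\ne y_b\qquad\text{for all }a\in T\setminus J\text{ and }b\in A.
\]
(If $J=T$, any $h\neq1$ will do.) For $a\in J$ the point $y_a$ is irrational, so $h$ is the identity near it.

These conditions on $y$ are open, so they also hold for a tuple $(ag)_{a\in A}$ with $g\in\Gamma$. Replacing $h$ by $ghg^{-1}$ completes this step.

\medskip\noindent\emph{Step 3: in fact $J=T$.}
Put $h_n=w_nhw_n^{-1}$, and let $B$ be the non-empty open set $J\rho^{-1}$. On each compact subset of $B$, the map $h_n$ is the identity for large $n$. If $x\rho=b\in T\setminus J$, then $xh_n$ converges to the point $c_b=bh\rho'$, which depends only on $b$. If $J=T$, then $B=M\setminus R$, and the elements $h_n$ prove the proposition.

Suppose $J\ne T$, and put $C=\{c_b:b\in T\setminus J\}$. Let $z\in\Theta$ be any tuple in the $\Gamma$-orbit of $(y_a)_{a\in T}$. Its coordinates are irrational, so they avoid every translate of $R$. The limit $z^*=\lim_n zh_n$ lies in $\Theta$. By $(\dagger)$, it is obtained from $z$ by keeping the coordinates which lie in $B$ and replacing the others by the points $c_b$, one for each $b\in T\setminus J$.

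Let $g\in\Gamma$ satisfy $Cg\cap R=\emptyset$, and put $J_g=T\setminus Cg\rho$. Applying $(\dagger)$ to $z^*g$ gives
\[
\{z_ag\rho: z_a\in B\}=J_g .
\]
Applying $(\dagger)$ to $zg$ then gives, for every $a\in T$,
\[
z_a\in B\iff z_ag\in J_g\rho^{-1}.
\]
The set $J_g$ does not depend on $z$. As $z$ varies, its coordinates fill out a dense invariant subset of $M$. Since $B$ and $J_g\rho^{-1}$ are open, it follows that
\[
\overline{B}g=\overline{J_g\rho^{-1}}.
\]

There are only finitely many subsets $J_g$ of $T$. So the elements $g$ with $Cg\cap R=\emptyset$ lie in finitely many cosets of the setwise stabilizer of $\overline B$. The remaining elements of $\Gamma$ lie in finitely many cosets of stabilizers of points of $C$, and these stabilizers have infinite index. By (N), the stabilizer of $\overline B$ has finite index in $\Gamma$. But $\overline B$ is closed and non-empty, and it misses the non-empty open set $(T\setminus J)\rho^{-1}$. This contradicts the hypothesis on $M$.
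\end{proof}

\subsection{The alternative for finitely generated subgroups}

Throughout this subsection $G\le V$ is finitely generated, $Z$ and $s$ are as in Lemma \ref{elliptic}, and
\[
N=G^0_{\Fix(s)}.
\]
Since $G$ acts on $Z$ as a finite group, there is a finite subset of $Z$ whose pointwise stabilizer fixes all of $Z$. Its union $F_0$ with $I(s)$ is a finite set with $N=G^0_{F_0}$.

\begin{proposition}\label{kernels}
If $N=1$, then there are a finite index subgroup $G_0\le G$, normal subgroups $K_1,\dots,K_r$ of $G_0$, and points $x_1,\dots,x_r\in\CC$ such that:
\begin{enumerate}
\item $\Phi=K_1\cap\dots\cap K_r$ is finite, while every proper subfamily has infinite intersection;
\item $K_i$ is a finite index subgroup of $(G_0)^0_{x_i}$, so that $G_0/K_i$ is virtually free.
\end{enumerate}
Here the empty intersection means $G_0$.
\end{proposition}

\begin{proof}
Assume that $G$ is infinite, since otherwise $r=0$ works. Then $X=\CC\setminus Z$ is non-empty.

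\medskip\noindent\emph{Choosing the subgroups.}
A finite index subgroup of $G$ contains a power of $s$, so each of its minimal sets in $X$ meets $I(s)$. It therefore has at most $|I(s)|$ of them. Among the finite index subgroups acting trivially on $Z$, choose $G_0$ with the largest number of minimal sets in $X$, and call these sets $M_1,M_2,\dots$.

Each $M_i$ is minimal for every finite index subgroup of $G_0$. Indeed, it is a finite union of minimal sets for the normal core of such a subgroup, and by the choice of $G_0$ there is only one of these. In particular, $M_i$ is a point or is infinite. Replace $s$ by a power lying in $G_0$. The hypothesis $N=1$ gives
\begin{equation}\label{base}
(G_0)^0_{I(s)}=1.
\end{equation}

Put $K_i=(G_0)^0_{M_i}$, and let $k\in\bigcap_iK_i$. The $G_0$-orbit closure of the tuple $I(s)$ contains a minimal set, and the coordinates of any tuple in that set lie in $\bigcup_iM_i$. So $k$ is the identity near $I(s)g$ for some $g\in G_0$, and \eqref{base} gives $k=1$. Thus $\bigcap_iK_i=1$, and we can discard indices until (1) holds.

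Suppose that (2) fails for a remaining index $i$. That is, with $M=M_i$, suppose $K_i$ has infinite index in $(G_0)^0_x$ for every $x\in M$. Then $M$ is not a point, so it is infinite and has no isolated points. Hence $K_i$ is the kernel of the action on $M$. Write bars for images in $\operatorname{Homeo}(M)$. Let $L=\bigcap_{j\ne i}K_j$, taken over the remaining indices. This is an infinite normal subgroup of $G_0$ which acts on $M$ with finite kernel $\Phi$.

\medskip\noindent\emph{Small supports in $L$.}
We claim that there is a finite set $R'\subset M$, each of whose neighborhoods in $M$ contains the support of a non-trivial element of $\bar L$. Put $R=R(s)\cap M$.

Suppose first that $L$ has a finite orbit in $M$, of size $c$. The points of $M$ whose $L$-orbits have size at most $c$ form a closed $G_0$-invariant set, which must be $M$. So all point stabilizers in $\bar L$ are infinite, and Proposition \ref{small} gives the claim with $R'=R$.

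Otherwise, (N) gives $l_0\in L$ with $Rl_0\cap R=\emptyset$. Let $O$ be any neighborhood of $R$ in $M$ with $Ol_0\cap O=\emptyset$. Proposition \ref{small}, applied to the normal subgroup $G_0$ itself, gives $h\in G_0$ with $\bar h\ne1$ supported in $O$. On $M$, the commutator $[h,l_0]\in L$ is non-trivial and supported in $O\cup Ol_0$. So the claim holds with $R'=R\cup Rl_0$.

By (N), some translate of $R'$ misses $I(s)$. Conjugating, we obtain $l\in L$ such that $\bar l\ne1$ is supported in a compact subset of $M\setminus\Fix(s)$. After passing to a power, $\bar l$ has prime or infinite order.

\medskip\noindent\emph{The contradiction.}
By Lemma \ref{displace}, there is a positive power $t$ of $s$ such that $\Gamma=\langle l,t\rangle$ satisfies $\bar\Gamma=\langle\bar l\rangle\wr\langle\bar t\rangle$. Let $B\le L$ be the normal closure of $l$ in $\Gamma$. The kernel of $\Gamma\to\bar\Gamma$ lies in $B$, hence in $\Phi$, so it is finite. The base group $\bar B$ is the additive group of one of the integral domains $(\Z/p)[t^{\pm1}]$ or $\Z[t^{\pm1}]$, and its subgroups normalized by $\bar t$ are the ideals. The group $\Gamma$ is not virtually free, so by Lemma \ref{vfree} every $\Gamma^0_x$ is infinite.

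Let $x\in I(s)$. Then $t$ normalizes $\Gamma^0_x$, and no non-trivial power of $t$ lies in $\Gamma_x^0$. Since $\langle t\rangle$ has finite index in the preimage of $\langle\bar t\rangle$, the infinite group $\Gamma_x^0$ is not contained in that preimage. Choose $\gamma\in\Gamma^0_x$ with $\bar\gamma\notin\langle\bar t\rangle$. Then $[\gamma,t]$ lies in $B\cap\Gamma^0_x$ and has non-trivial image. So the image of $B\cap\Gamma^0_x$ in $\bar B$ is a non-zero ideal.

The intersection of these ideals, over the finite set $I(s)$, is a non-zero ideal and so is infinite. Let $B'$ be its preimage in $B$. Each group $B'\cap\Gamma^0_x$ maps onto this ideal, so it has finite index in $B'$. Therefore $\Gamma^0_{I(s)}$ is infinite, contradicting \eqref{base}.

This proves that each $K_i$ has finite index in some $(G_0)^0_{x_i}$. The quotient $G_0/K_i$ is virtually free by Lemma \ref{vfree}.
\end{proof}

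\begin{proof}[Proof of Theorem \ref{alternative}]
If (1) holds, then $N=1$ by Lemma \ref{displace}, so (2) holds with $F=F_0$.

If (2) holds, then again $N=1$ by Lemma \ref{displace}. By Proposition \ref{kernels}, $G_0$ maps with finite kernel to a finite product of virtually free groups. Passing to a finite index subgroup gives (3).

If (3) holds, then every solvable subgroup of $G$ has a finite index subgroup with finite commutator subgroup, because solvable subgroups of free groups are cyclic. This fails for $C\wr\Z$, so (1) holds.
\end{proof}

\begin{proposition}\label{noah}
If $G^0_x$ is infinite for every $x\in\CC$, then $G$ contains $\Z^2$ or some $(\Z/p)\wr\Z$, and $G$ is not acylindrically hyperbolic.
\end{proposition}

\begin{proof}
Suppose $N\ne1$. By Lemma \ref{displace}, $G$ contains $\Z\wr\Z$ or some $(\Z/p)\wr\Z$, and each element of infinite order in $N$ lies in a copy of $\Z^2$. By the same lemma, $N\cap N^g=G^0_{F_0\cup F_0g}$ is infinite for all $g$, so $N$ is s-normal. By (O), $G$ is not acylindrically hyperbolic.

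Suppose $N=1$, and apply Proposition \ref{kernels}. The hypothesis forces $r\ge2$. The groups $L_1=\bigcap_{j\ne1}K_j$ and $L_2=\bigcap_{j\ne2}K_j$ are infinite and normal in $G_0$, and $L_1\cap L_2=\Phi$. Each $L_i$ maps with finite kernel to the virtually free group $G_0/K_i$, so it contains elements of infinite order.

Let $a\in L_1$ and $b\in L_2$ be any such elements. The commutators $[a,b^n]$ lie in the finite group $\Phi$, so $a$ commutes with some $b^n\neq1$. Also $\langle a\rangle\cap\langle b\rangle=1$, so $\langle a,b^n\rangle\cong\Z^2$. If $G$ were acylindrically hyperbolic, then (O), applied to $G_0\le G$ and then to $L_1\le G_0$, would allow us to choose $a$ loxodromic. This is impossible.
\end{proof}

\subsection{Removing finite generation}

A locally virtually free group need not lie in $\PP$, so Lemma \ref{vfree} is not enough for Theorem \ref{classification}. We use the tree of germs to verify the standard Mittag-Leffler criterion for a direct limit of projective modules to be projective.

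\begin{proposition}\label{cd}
Let $G$ be any subgroup of $V$. If $G_x^0$ is finite for some $x\in\CC$, then $G\in\PP$.
\end{proposition}

\begin{proof}
List $G$ as $f_1,f_2,\dots$, and put $G_n=\langle f_1,\dots,f_n\rangle$. Let $\Gamma_n$ be the graph with vertex set $G$ and an edge from $g$ to $gf_j$ for each $g\in G$ and $j\le n$. The group $G$ acts on $\Gamma_n$ on the left, with finitely many orbits of edges.

For a function $\varphi\colon G\to\Q$, let $\delta_n\varphi$ be its coboundary, which takes the value $\varphi(gf_j)-\varphi(g)$ on the edge from $g$ to $gf_j$. We identify sets with their indicator functions. Let $D_n$ be the space of finitely supported coboundaries on $\Gamma_n$. For $m\ge n$ there is a restriction map $D_m\to D_n$. The first two steps show that, for fixed $n$, the images of these maps are eventually constant.

\medskip\noindent\emph{Step 1: thin bonds span $D_m$.}
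The map $\theta(g)=(x,0)g$ sends $G$ to a $3$-regular tree $\TT$, with fibers of size at most $|G_x^0|$. For each $j$, the distances from $\theta(g)$ to $\theta(gf_j)$ are bounded. A \emph{half-tree} is a component of $\TT$ with one edge deleted. For each $j$ there is thus a constant $b_j$ such that $\delta_jP$ has at most $b_j$ edges in its support whenever $P$ is a singleton or the $\theta$-preimage of a half-tree.

Call $P\subset G$ \emph{$m$-thin} if $\delta_jP$ has at most $b_j$ edges in its support for every $j\le m$. Let $\mathcal B_m$ be the set of coboundaries $\delta_mP$, where $P$ is an $m$-thin bond of $\Gamma_m$. By (TW), $\mathcal B_m$ consists of finitely many $G$-orbits.

If $P$ is $m$-thin, then $\delta_mP$ is a sum of elements of $\mathcal B_m$ with disjoint supports. To see this, work in one component $Y$ of $\Gamma_m$ at a time. For each component $P'$ of $P\cap Y$ and each component $Q$ of $Y\setminus P'$, take the bond $Y\setminus Q$. The boundary edges of these bonds partition those of $P$, with matching signs, so the bonds are $m$-thin. In particular, every element of $\mathcal B_{m+1}$ restricts to a sum of elements of $\mathcal B_m$ with disjoint supports.

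We now check that $\mathcal B_m$ spans $D_m$. It suffices to consider $\delta_m\varphi\in D_m$ with $\varphi$ vanishing outside one component $Y$. Choose a finite subtree $\TT_0$ containing the $\theta$-images of the endpoints of all edges in the support of $\delta_m\varphi$. Its complement is a finite union of half-trees $\mathcal H$. Partition $Y$ into the singletons lying over $\TT_0$ and the components of the sets $Y\cap\theta^{-1}(\mathcal H)$. An edge of $\Gamma_m$ leaving such a component also leaves $\theta^{-1}(\mathcal H)$. So the pieces of the partition are $m$-thin and finite in number. Since $\varphi$ is constant on each piece, $\delta_m\varphi$ lies in the span of $\mathcal B_m$.

\medskip\noindent\emph{Step 2: the images stabilize.}
Fix $n$. For $m\ge n$, let $\Sigma_m\subset D_n$ be the set of non-zero restrictions of elements of $\mathcal B_m$. Its span $J_m$ is the image of $D_m$. Put $J=\bigcap_mJ_m$. Define the \emph{weight} of an element of $D_n$ to be the size of its support. Elements of $\Sigma_m$ have weight at most $b_n$.

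We show by induction on $c\ge0$ that, for large $m$, all elements of $\Sigma_m$ of weight at most $c$ lie in $J$. The case $c=0$ is vacuous. Assume the statement for $c-1$ and all $m\ge m_0$, and let $\Sigma'_m$ be the set of elements of $\Sigma_m\setminus J$ of weight $c$.

For $m\ge m_0$, an element of $\Sigma'_{m+1}$ is a sum of elements of $\Sigma_m$ with disjoint supports. If there were two or more summands, each would have weight less than $c$ and would lie in $J$. So there is only one, and $\Sigma'_{m+1}\subset\Sigma'_m$. These sets are unions of finitely many $G$-orbits, so the sequence stabilizes. An element of the stable set would lie in every $J_m$, and hence in $J$. So the stable set is empty, which completes the induction. Taking $c=b_n$ gives $J_m=J$ for large $m$.

\medskip\noindent\emph{Step 3: the augmentation ideal is projective.}
Let $\Delta_n$ be the left ideal of $\Q G$ generated by the elements $f_j-1$ with $j\le n$. The union $\Delta$ of these ideals is the augmentation ideal. Each $G_n$ is virtually free by Lemma \ref{vfree}. The module $\Delta_n$ is induced from the augmentation ideal of $\Q G_n$, so by (D) it is finitely generated and projective.

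Taking the coefficient of $1$ identifies $\Hom_{\Q G}(\Delta_n,\Q G)$ with the linear functionals on $\Delta_n$ which vanish on all but finitely many of the elements $gf_j-g$, $j\le n$. These functionals are exactly the elements of $D_n$. Hence, for every left $\Q G$-module $E$,
\[
\Hom_{\Q G}(\Delta_n,E)\cong D_n\otimes_{\Q G}E,
\]
compatibly with restriction. By Step 2, the images in this inverse system stabilize, so its $\varprojlim^1$ vanishes. The projective resolution $0\to\bigoplus\Delta_n\to\bigoplus\Delta_n\to\Delta\to0$ of the direct limit now gives
\[
\operatorname{Ext}^1_{\Q G}(\Delta,E)={\varprojlim}^1\Hom_{\Q G}(\Delta_n,E)=0.
\]
So $\Delta$ is projective, and $G\in\PP$ by (D).
\end{proof}

\subsection{No other free products embed in $V$}

\begin{lemma}\label{goodpoint}
Let $G\le V$ act acylindrically and non-elementarily on a hyperbolic space. Then there are a loxodromic element $g\in G$ and a point $x\in\CC$ fixed by $g$ such that $G^0_x$ is finite.
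\end{lemma}

\begin{proof}
Write $G$ as an increasing union of finitely generated groups $G_n$, where $G_1$ contains two independent loxodromic elements. Let $g\in G_1$ be loxodromic and pure. By Proposition \ref{noah}, there are points $x_n$ with $(G_n)^0_{x_n}$ finite. Since $g$ has infinite order, $x_n\notin U(g)$, so the sequence $x_ng^j$ converges to a point $x_n'\in I(g)$.

Any finite subset of $(G_n)^0_{x'_n}$ lies in $(G_n)^0_{x_ng^j}$ for large $j$. The latter group is conjugate to $(G_n)^0_{x_n}$, so $(G_n)^0_{x'_n}$ is finite. As $I(g)$ is finite, one point $x\in I(g)$ has $(G_n)^0_x$ finite for infinitely many $n$, and hence for all $n$.

Each finite group $(G_n)^0_x$ is normalized by $g$, so it is centralized by a non-trivial power of $g$. Thus $G^0_x$ is a torsion subgroup of the virtually cyclic group $E(g)$, and is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
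Groups in $\PP$ embed by Theorem \ref{embedding}. An acylindrically hyperbolic subgroup of $V$ lies in $\PP$ by Lemma \ref{goodpoint} and Proposition \ref{cd}. This proves the second statement.

For the first, $H_1*H_2$ lies in $\PP$ if and only if both factors do. It is acylindrically hyperbolic unless both factors have order two, and in that case it lies in $\PP$ and embeds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
(1) If some $G_x^0$ is finite, apply Lemma \ref{vfree}. Otherwise apply Proposition \ref{noah}. A hyperbolic group contains neither $\Z^2$ nor an infinite torsion subgroup.

(2) Suppose $G$ is torsion-free and contains no $\Z^2$. Write $G$ as an increasing union of finitely generated groups $G_n$. By Proposition \ref{noah}, the decreasing closed sets $\{x:(G_n)^0_x=1\}$ are non-empty. At a common point $x$ we have $G^0_x=1$. So $G\in\PP$ by Proposition \ref{cd}, and $G$ is free.

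(3) Apply Lemma \ref{goodpoint} to the action on the Bass--Serre tree. The finite group $G^0_x$ fixes a vertex. It is normalized by $g$, so it also fixes the image of that vertex under $g$, which is a different vertex. Edge stabilizers are trivial, so $G^0_x=1$.

The set $\Omega=\{y\in\CC:G^0_y=1\}$ is thus non-empty, closed and invariant. For $y\in\Omega$, the homomorphism $\lambda(\cdot,y)$ embeds $G_y$ in $\Z$, so $y$ has an infinite orbit. A minimal subset of $\Omega$ is therefore uncountable, and contains an irrational point $y$. For this point $G_y=G^0_y=1$. Let $P_i$ be the set of points $yw$, where $w$ runs over the non-trivial elements of $G$ whose reduced form ends with a letter from $H_i$. These two sets have the required properties.
\end{proof}

\end{document}
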